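\documentclass[leqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ee}{\varepsilon}
\newcommand{\hF}{h_{\mathrm{F}}}
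\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\title{Pad\'e approximation in two variables and transcendence\\ of the Faltings height of CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\omega$ be a non-zero period of an elliptic curve over $\Qb$ with complex multiplication. We prove that $\omega e^{\alpha}$ and $\omega e^{\alpha}/\pi$ are transcendental for every algebraic number $\alpha$, and we give a measure of approximation. It follows that the Faltings height of every CM elliptic curve is transcendental, and that so is $\zeta_K'(0)$ for every imaginary quadratic field $K$. We construct Pad\'e approximants in two variables, one for the exponential function and one for a hypergeometric function, and evaluate them on a large part of an isogeny class. The decisive gain comes from the growth of the height of singular moduli.
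\end{abstract}

\section{Introduction}

Let $E$ be the elliptic curve $y^2=4x^3-g_2x-g_3$ with $g_2,g_3\in\Qb$. A \textsl{period} of $E$ is the integral of $dx/y$ along a closed path in $E(\C)$. Choose a number field $k$ over which $E$ is semistable, and a non-zero element $\vartheta$ of the module $\Omega_E$ of invariant differentials of its N\'eron model. The \textsl{Faltings height} of $E$ is the real number
\begin{equation}\label{eq:faltings}
 \hF(E)=\frac{1}{[k:\Q]}\Big(\log\#(\Omega_E/\cO_k\vartheta)-\frac12\sum_{\sigma:k\to\C}\log\Big(\frac i2\int_{E^\sigma(\C)}\vartheta^\sigma\wedge\overline{\vartheta^\sigma}\Big)\Big),
\end{equation}
which does not depend on these choices \cite{Fa}. The heights of two isogenous curves differ by the logarithm of an algebraic number. By the Hermite--Lindemann theorem, $\hF$ therefore takes at most one algebraic value on each isogeny class. This says nothing about a given curve, and to our knowledge the irrationality of $\hF(E)$ was not known for any given $E$. If $E$ has complex multiplication (CM) and $\omega$ is a non-zero period, then $e^{-\hF(E)}$ is an algebraic multiple of $\omega$. The problem is then to separate $\omega$ from the values of the exponential function.

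\medskip

Much is known about $\omega$ itself. Th.~Schneider \cite{Sch} proved that $\omega$ and $\omega/\pi$ are transcendental, and the linear relations between such numbers are described in the books of D.~Masser \cite{Ma} and of A.~Huber and G.~W\"ustholz \cite{HW}. In the CM case, G.~V.~Chudnovsky \cite{Ch} showed that $\omega$ and $\pi$ are algebraically independent, and Yu.~V.~Nesterenko \cite{Ne} added $e^{\pi\sqrt{|d_K|}}$ to the list, where $d_K$ is the discriminant of the CM field. Rational approximations to real CM periods are the subject of recent work of D.~V.~Chudnovsky and G.~V.~Chudnovsky \cite{CC26}. None of these results involves $e^\alpha$ with $\alpha$ algebraic. For logarithms of gamma values and related $L$-values, see S.~Gun, M.~R.~Murty and P.~Rath \cite{GMR} and M.~R.~Murty and V.~K.~Murty \cite{MM}. Their unconditional results rest on Baker's theorem, which applies to combinations in which the period cancels. More generally, M.~Kontsevich and D.~Zagier \cite{KZ} expect that $e$ is not a period, and it is conjectured that a common value of an $E$-function and of a $G$-function is algebraic, see S.~Fischler and T.~Rivoal \cite{FR}.

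\medskip

We prove that neither $\omega$ nor $\omega/\pi$ has the form $\beta e^\alpha$ with $\alpha,\beta\in\Qb$ when $E$ has CM. This settles the transcendence of $\hF(E)$ for all CM elliptic curves.

\medskip

Here is an outline of the proof. Let $\Theta$ be $\omega/\pi$ or $1/\omega$, and let $X$ be large. The isogeny class of $E$ provides about $X^2$ algebraic points $(x,\by)$ of $\C\times\C^2$, where $1/x$ is a singular modulus. At those conjugates for which $x$ is small, a fixed linear form $\ell(x,\by)$ with hypergeometric coefficients takes a value $a\Theta$, and $a$ belongs to a set of only $O(X)$ quadratic integers, up to fourth roots of unity.

\medskip

Suppose that $\Theta=\beta e^\alpha$. We consider the polynomials $P(z,x,\bY)$, of degree $O(X)$ in $\bY=(Y_0,Y_1)$, whose restrictions to the hypersurfaces $\ell(x,\bY)=a\beta e^z$ vanish to high order at $z=x=0$. Siegel's lemma and the product formula show that almost all of them vanish to high order at the points $(\alpha,x,\by)$. Indeed, the cost of one Pad\'e condition does not grow with $X$, while the gain at each point is proportional to the height of $x$, which is at least a constant times $\log X$. The exceptional polynomials thus account for a proportion $O(1/\log X)$ of the dimension. On the other hand, two zero estimates show that this proportion is bounded below.

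\medskip

Several ingredients are classical. The use of the variables $\bY$ is a form of the graded Pad\'e approximation of \cite{Chgraded}. Adding up the gains at all places where $x$ is small is the principle of E.~Bombieri's global relations \cite{Bo}. Hypergeometric functions were applied to elliptic periods by Y.~Andr\'e \cite{An}, and extrapolation along an isogeny class goes back to \cite{BDGP}. Our zero estimates are variants of Shidlovskii's lemma \cite{Sh}.

\medskip

The main result is stated in Section~\ref{sec:main}. The points $(x,\by)$ are introduced in Section~\ref{sec:points} and the Pad\'e approximants in Section~\ref{sec:pade}. Sections~\ref{sec:vanishing} and~\ref{sec:zero} give an upper bound and a lower bound for the rank of the same evaluation map. We compare them in Section~\ref{sec:proof}, and Section~\ref{sec:examples} contains examples.

\section{Notation and main result}\label{sec:main}

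We view $\Qb$ as a subfield of $\C$. We denote by $h$ the absolute logarithmic Weil height, and put $H=e^h$ and $\log^+=\max\{\log,0\}$. The \textsl{length} of a polynomial is the sum of the absolute values of its coefficients. Throughout, $\omega$ is a non-zero period of an elliptic curve over $\Qb$ with CM by an imaginary quadratic field $K$, and $\Theta$ is one of the two numbers
\[
 \omega/\pi\quad\text{and}\quad 1/\omega .
\]

\begin{theorem}[Main Theorem]\label{main}
Let $d\ge1$, $R_0\geq 1$ and $\ee>0$. There exists $C_0=C_0(\omega,d,R_0,\ee)>0$ such that
\[
 |\Theta-\beta e^{\alpha}|\ \ge\ \exp\big(-C_0\,(h(\beta)+H(\alpha)^{\ee})\big)
\]
for all algebraic numbers $\alpha,\beta$ with $[\Q(\alpha,\beta):\Q]\le d$ and $0<|\alpha|\le R_0$.
\end{theorem}

\begin{corollary}[logarithms of periods]\label{cor:log}
For every $\alpha\in\Qb$, the numbers $\omega e^\alpha$ and $\omega e^\alpha/\pi$ are transcendental. Equivalently, for every $\beta\in\Qb^\times$, all the logarithms of $\beta\omega$ and of $\beta\omega/\pi$ are transcendental.
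\end{corollary}

\begin{corollary}[Faltings height]\label{cor:faltings}
For every CM elliptic curve $E$ over $\Qb$, the numbers $\hF(E)$ and $\hF(E)+\log\pi$ are transcendental.
\end{corollary}

Let $\zeta_K$ be the Dedekind zeta function of $K$ and let $\gamma$ be Euler's constant. The Euler--Kronecker constant $\gamma_K$ is the constant term in the Laurent expansion of $\zeta_K'/\zeta_K$ at $s=1$.

\begin{corollary}[zeta functions]\label{cor:zeta}
For every imaginary quadratic field $K$, the numbers $\zeta_K'(0)$ and $\gamma_K-2\gamma$ are transcendental.
\end{corollary}

\begin{remark}
Formula \eqref{eq:faltings} is the original normalization of Faltings. Deligne's normalization $\hF(E)+\frac12\log\pi$ involves $\omega^2/\pi$ and is not covered. Our method does not apply to curves without CM either.
\end{remark}

\section{A hypergeometric system and its values at singular moduli}\label{sec:points}

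Put $\theta=x\,d/dx$, $u=u(x)=1-1728x$ and
\[
 F(x)={}_2F_1\Big(\frac1{12},\frac5{12};1;1728x\Big),\qquad \ell(x,\bY)=Y_0F(x)+Y_1\theta F(x).
\]
The function $F$ is a solution of $u\,\theta^2y=864x\,\theta y+60x\,y$. Let $E_2,E_4,E_6$ be the normalized Eisenstein series. For $\im\tau$ large and $x=1/j(\tau)$, we have
\begin{equation}\label{eq:fricke}
 E_4(\tau)=F^4,\qquad E_6(\tau)=\sqrt u\,F^6,\qquad E_2(\tau)=\sqrt u\,F\,(F+12\,\theta F).
\end{equation}
The first identity is due to Fricke and Klein (see \cite[\S5.4]{Za}). The other two follow from $E_6^2=uE_4^3$ and from Ramanujan's formula $q\,dE_4/dq=(E_2E_4-E_6)/3$, where $q=e^{2\pi i\tau}$ and $q\,d/dq=(E_6/E_4)\theta$. Since $E_4\in1+8q\Z[[q]]$ and $q\in x\Z[[x]]$, we have $F\in1+x\Z[[x]]$. We fix $r_0\in(0,1/1728)$ such that $|F|\ge1/2$ and $|\theta F|\le1$ for $|x|\le r_0$.

The form $\ell$ is constant along the solutions of the dual system
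\begin{equation}\label{eq:system}
 u\,\theta\bY=\bY A(x),\qquad A(x)=\begin{pmatrix}0&-u\\-60x&-864x\end{pmatrix}.
\end{equation}
In other words $\delta\ell=0$, where
\[
 \delta=xu\frac{\partial}{\partial x}-60xY_1\frac{\partial}{\partial Y_0}-(uY_0+864xY_1)\frac{\partial}{\partial Y_1}.
\]
The solutions of \eqref{eq:system} are the vectors $\sqrt u\,(-\theta y,y)$, where $y$ solves the equation of $F$. The singularities $0$, $1/1728$ and $\infty$ are regular. A point $p=(x_p,\by_p)\in\C\times\C^2$ is called \textsl{ordinary} if $x_pu(x_p)\ne0$ and $\by_p\neq0$. We then denote by $\bY_p(x)$ the local solution of \eqref{eq:system} with $\bY_p(x_p)=\by_p$.

\begin{lemma}\label{lem:dense}
If $p$ is ordinary and $B\in\C[x,\bY]$ is non-zero, then $B(x,\bY_p(x))$ is not identically zero.
\end{lemma}

\begin{proof}
The equation of $F$ is irreducible because $1/12$ and $5/12$ are not integers, and its local monodromy at $0$ is a non-trivial unipotent matrix. So the monodromy group of \eqref{eq:system} contains two non-trivial unipotent matrices with distinct fixed lines, and its Zariski closure contains $\mathrm{SL}_2$. The orbit of a non-zero vector is therefore Zariski dense in $\C^2$. The lemma follows by analytic continuation.
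\end{proof}

Let $\cO$ be the ring of integers of $K$, and let $V_K=\sqrt{|d_K|}/2$ be its covolume in $\C$. The lattice $\omega\cO$ is commensurable with the period lattice containing $\omega$, so its invariants $g_2,g_3$ are algebraic. We fix a number field $K_0$ containing these invariants, $K$ and $i$.

\begin{lemma}\label{lem:points}
There are constants $\nu\ge1$ and $r_1\in(0,r_0/4]$ and, for each $X\ge1$, a finite set $\cP_X$ of ordinary points with algebraic coordinates, with the following properties.

$({\rm i})$ The set $\cP_X$ is stable under $\mathrm{Gal}(\Qb/K_0)$.

$({\rm ii})$ If $j$ is a singular modulus of discriminant $f^2d_K$ with $2\le f\le X$, then $x_p=1/j$ for some $p\in\cP_X$.

$({\rm iii})$ If $p\in\cP_X$ and $|x_p|\le r_1$, then there is a non-zero $a\in\cO\cup i\cO$ such that
\[
 \ell(x_p,\by_p)=a\Theta\quad\text{and}\quad |a|^2\log(1/|x_p|)\le\nu X.
\]
\end{lemma}

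\begin{proof}
Choose $N_0$ such that each ideal class of $K$ contains an integral ideal of norm at most $N_0$. Consider a sublattice $\Lambda\subset\cO$ of index $N\le N_0X$ with $j(\Lambda)\neq0,1728$. Let $g_2,g_3$ be the invariants of $\omega\Lambda$. Let $s$ be the number such that the quasi-period of the Weierstrass zeta function at each $l\in\omega\Lambda$ is $sl+\pi\bar l/V$, where $V$ is the covolume of $\omega\Lambda$. For each $w$ with $w^4=12g_2$, put $x=1/j(\Lambda)$ and
\[
 \by=\Big(\frac2w,\,0\Big)\ \ \text{if }\Theta=\frac\omega\pi,\qquad
 \by=NV_K\Big(\frac{36g_3}{w^5}-\frac{2s}{w},\ \frac{432g_3}{w^5}\Big)\ \ \text{if }\Theta=\frac1\omega.
\]
We define $\cP_X$ as the set of all these points $(x,\by)$. They are ordinary because $g_2g_3\neq0$.

\medskip

$({\rm i})$ The pairs $(g_2,g_3)$ which occur for a given $N$ are those with $g_2g_3\ne0$ whose Weierstrass curve has an isogeny of degree $N$ to the curve of $\omega\cO$ preserving $dx/y$. This finite set is stable under $\mathrm{Aut}(\C/K_0)$. The periods of the form $(x+s)dx/y$ are the numbers $-\pi\bar l/V$. Hence $s$ is the only number for which the de Rham class of this form is an eigenvector of the complex multiplications, and this characterization is compatible with automorphisms of $\C$. Since $V_K\in K_0$, the finite set $\cP_X$ is stable under $\mathrm{Aut}(\C/K_0)$. In particular its points are algebraic.

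\medskip

$({\rm ii})$ Write $j=j(\Lambda)$, where $\Lambda\subset K$ is an invertible module over the order of conductor $f$. Scale $\Lambda$ so that $\Lambda\cO$ is an integral ideal of norm at most $N_0$. Since $[\Lambda\cO:\Lambda]=f$, the index of $\Lambda$ in $\cO$ is at most $N_0X$.

\medskip

$({\rm iii})$ Write $\Lambda=\lambda(\Z+\Z\tau)$ with $\tau$ in the standard fundamental domain. Then $\lambda\in\cO$ and $|\lambda|^2\im\tau=NV_K$. If $r_1$ is small enough and $|x|\le r_1$, then \eqref{eq:fricke} holds and $\log(1/|x|)\le7\im\tau$. Thus $|\lambda|^2\log(1/|x|)\le\nu X$ with $\nu=7N_0V_K$. For $l=\omega\lambda$, we have
\[
 12g_2=\Big(\frac{2\pi}l\Big)^4E_4(\tau),\qquad 216g_3=\Big(\frac{2\pi}l\Big)^6E_6(\tau),\qquad 12s=\Big(\frac{2\pi}l\Big)^2\Big(E_2(\tau)-\frac3{\pi\im\tau}\Big).
\]
Changing $w$ multiplies $\by$ by a fourth root of unity, so we may suppose that $w=2\pi F/l$. If $\Theta=\omega/\pi$, then $\ell(x,\by)=2F/w=\lambda\Theta$. If $\Theta=1/\omega$, then $216g_3/w^6=\sqrt u$, and \eqref{eq:fricke} gives
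\[
 \ell(x,\by)=\frac{NV_Kw}{6F}\Big(E_2(\tau)-\frac{12sF^2}{w^2}\Big)=\frac{NV_K\pi}{3l}\cdot\frac{3}{\pi\im\tau}=\bar\lambda\,\Theta.\qedhere
\]
\end{proof}

The last computation is the one behind Ramanujan's series for $1/\pi$, see \cite{CC88}. We also need the following consequence of work of P.~Colmez and of Y.~Nakkajima and Y.~Taguchi, for which we refer to \cite[\S1 and \S4]{BHK}. There is an absolute constant $c>0$ such that each singular modulus $j$ of discriminant $\Delta$ satisfies
\begin{equation}\label{eq:colmez}
 h(j)+1\ge c\log|\Delta|.
\end{equation}

\begin{lemma}\label{lem:B}
Let $d\ge1$. There is $c_1\in(0,1]$ such that, for $X$ large in terms of $d$ and for each number field $K_1$ of degree at most $d$, there is a subset $\cB\subset\cP_X$ with the following properties.

$({\rm i})$ We have $\#\cB\ge c_1X^2$, and the numbers $x_p$ with $p\in\cB$ are pairwise distinct.

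$({\rm ii})$ For $p\in\cB$ we have $h(x_p)\ge c_1\log X$, and the mean of $\log^+|1/x'|$ over the conjugates $x'$ of $x_p$ over $K_1$ is at least $h(x_p)$.
\end{lemma}

\begin{proof}
Let $\sqrt X\le f\le X$. The singular moduli $j$ of discriminant $f^2d_K$ are algebraic integers and form one Galois orbit over $\Q$. By the class number formula for orders, there are at least $\varphi(f)/3$ of them, where $\varphi$ is Euler's function (see \cite{Cox}). Their common height is the mean of $\log^+|j|$. Hence the mean of $\log^+|j|$ over some orbit of $\mathrm{Gal}(\Qb/K_1)$ is at least $h(j)$, and this orbit has at least $\varphi(f)/(3d)$ elements. For each $f$ and each $j$ in this orbit, choose one point of $\cP_X$ above $1/j$. We obtain (i) by summing over $f$, and (ii) follows from \eqref{eq:colmez} and $h(1/j)=h(j)$.
\end{proof}

\section{Construction of Pad\'e approximants}\label{sec:pade}

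From now on $\alpha,\beta$ are as in Theorem~\ref{main}. Put $K_1=K_0(\alpha,\beta)$. After replacing $d$ by $d[K_0:\Q]$, we may assume that $[K_1:\Q]\le d$. We use four positive integers
\[
 \mu,\quad\kappa,\quad X,\quad n_0,
\]
chosen in this order. Each one is sufficiently large in terms of $\omega,d,R_0,\ee$ and the preceding ones, and none depends on $\alpha$ or $\beta$. The letters $c,c_1,c_2,\dots$ denote positive constants depending only on $\omega,d,R_0,\ee$. The letter $C$ denotes positive constants which may also depend on $\mu,\kappa,X$, but not on $n_0,\alpha,\beta$. The values of $c$ and $C$ may change from line to line.

Let $n$ be the least integer such that
\begin{equation}\label{eq:n}
 n\ge n_0,\qquad n\ge H(\alpha)^{\ee/2},\qquad n\log n\ge n_0h(\beta),
\end{equation}
and put
\[
 D=\Big\lceil\frac{n\log n}{\log X}\Big\rceil,\qquad M=\mu D,\qquad k=\kappa X.
\]
As $X$ and $n_0$ are large, we have $k\le X^2$ and $D\le n^2$. For each of the finitely many constants $C$ which occur below, we also have
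\begin{equation}\label{eq:sizes}
 C\,(n+h(\beta))\le D,\qquad n\log n\le D\log X\le2n\log n,\qquad n\,h(\alpha)\le cD\log X.
\end{equation}

Let $\cA$ be the set of $a\in\cO\cup i\cO$ with $0<|a|^2\le\nu X$. For $a\in\cA$, put
\[
 m_a=\Big\lceil\frac{\nu XM}{|a|^2\log n}\Big\rceil .
\]
Since $\#\cA\le cX$ and $\sum_{a\in\cA}|a|^{-2}\le c\log X$, we have
\begin{equation}\label{eq:summ}
 \sum_{a\in\cA}m_a\le c\mu Xn.
\end{equation}
For $P\in\C[z,x,\bY]$ and $b\in\C$, the restriction of $P$ to the hypersurface $\ell(x,\bY)=be^z$ is
\[
 R_{P,b}(z,x,Y_1)=P\Big(z,\,x,\,\frac{be^z-Y_1\theta F(x)}{F(x)},\,Y_1\Big)\in\C[[z,x]][Y_1].
\]
Our Pad\'e approximants are the elements of the ideal $\cI\subset\C[z,x,\bY]$ defined by the conditions
\begin{equation}\label{eq:pade}
 R_{P,\sigma(a\beta)}\in(z^{m_a},x^M)\qquad\text{for all $a\in\cA$ and all embeddings $\sigma:K_0(\beta)\to\C$}.
\end{equation}
We write $\deg_{\bY}$ for the total degree in $Y_0,Y_1$.

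\begin{lemma}\label{lem:ideal}
$({\rm i})$ We have $\delta\cI\subset\cI$.

$({\rm ii})$ Let $\xi\in\C^\times$. If $(z-\xi)P\in\cI$ or $(x-\xi)P\in\cI$, then $P\in\cI$.

$({\rm iii})$ There is a non-zero $P\in\cI$ with $\deg_zP<n$, $\deg_xP\le D/2$ and $\deg_{\bY}P\le k$.
\end{lemma}

\begin{proof}
The condition $R_{P,b}\in(z^m,x^M)$ means that $P$ lies in the ideal $(\ell-be^z,z^m,x^M)$ of $\C[[z,x]][\bY]$. This ideal is stable under $\delta$, whence (i). The elements $z-\xi$ and $x-\xi$ are units of this ring, whence (ii). The polynomials in (iii) have at least $nDk^2/4$ coefficients. By \eqref{eq:summ}, the conditions \eqref{eq:pade} impose on them at most $d(k+1)M\sum_am_a\le c\mu^2kXDn$ linear equations. This is smaller than $nDk^2/4$ when $\kappa$ is large.
\end{proof}

Let $\cV$ be the complex vector space of $P\in\cI$ with $\deg_zP<2n$, $\deg_xP<2D$ and $\deg_{\bY}P\le2k$. We write its elements in the form
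\[
 P=\sum p_{i,j,e_0,e_1}\frac{z^i}{i!}\,x^jY_0^{e_0}Y_1^{e_1}.
\]
We say that $P$ is \textsl{small} if all the $p_{i,j,e_0,e_1}$ are rational integers of absolute value at most $X^D$.

\begin{proposition}\label{prop:small}
The small elements of $\cV$ span a subspace of codimension at most
\[
 c_2\,\kappa\mu^3\,\frac{X^2Dn}{\log X}.
\]
\end{proposition}

\begin{proof}
For $a\in\cA$, $m<m_a$, $v<M$ and $e\le2k$, consider $m!$ times the coefficient of $z^mx^vY_1^e$ in $R_{P,a\beta}$. This is a linear form in the $p_{i,j,e_0,e_1}$. Each of its non-zero coefficients has the shape
\[
 \pm\binom{e_0}{l}(a\beta)^l\binom mi l^{m-i}\times\big(\text{coefficient of $x^{v-j}$ in $(\theta F)^{e_0-l}F^{-e_0}$}\big)
\]
with $0\le l\le e_0\le2k$. The last factor is an integer, of absolute value at most $4^kr_0^{-M}$ by Cauchy's inequality. Moreover $\binom mil^{m-i}\le(2k+1)^m\le e^{Cn}$.

Choose a $\Q$-basis of $K_0(\beta)$ made of products $\xi\beta^l$, with $l<d$ and $\xi$ in a fixed integral basis of $K_0$. Multiply each of the above forms by each element of this basis, and take traces to $\Q$. The resulting rational system is equivalent over $\C$ to \eqref{eq:pade}. It has $S\le c\kappa\mu^2X^2Dn$ equations by \eqref{eq:summ}. The denominator of $\beta$ and the moduli of its conjugates are at most $H(\beta)^d$. After clearing denominators, the coefficients are therefore integers of absolute value at most
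\[
 r_0^{-M}e^{C(n+h(\beta))}\le e^{c\mu D}.
\]
Note that the exponent $c\mu D$ contains no factor which grows with $X$.

By the theorem of Bombieri and Vaaler \cite[Theorem~2]{BV}, the solution space of $S$ linear equations in $N$ unknowns, with integer coefficients bounded by $B\ge1$, has a basis of integer vectors whose maximum norms have product at most $(\sqrt NB)^S$. Here $N\le CnD\le e^D$, so this product is at most $e^{c\mu DS}$. Each norm is at least $1$. Hence at most $c\mu S/\log X$ of them exceed $X^D$.
\end{proof}

\section{Denominators and vanishing at the CM points}\label{sec:vanishing}

For an ordinary point $p$ and $P\in\C[z,x,\bY]$, put
\[
 \Phi_{P,p}(s,t)=P\big(\alpha+s,\ x_p(1+t),\ e^s\,\bY_p(x_p(1+t))\big)\in\C[[s,t]].
\]
Let $\cB$ be the set given by Lemma~\ref{lem:B}, and consider the ring homomorphism
\[
 J:\C[z,x,\bY]\longrightarrow\prod_{p\in\cB}\C[[s,t]]/(s^n,t^D),\qquad P\longmapsto(\Phi_{P,p})_{p\in\cB}.
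\]
The aim of this section is to show that $J$ kills the small elements of $\cV$, provided that
\begin{equation}\label{eq:hyp}
 |\Theta-\beta e^\alpha|\le e^{-\nu XM}.
\end{equation}

\begin{lemma}\label{lem:galochkin}
There are matrices $U_v\in\mathrm{Mat}_2(\Q[x])$ such that each solution of \eqref{eq:system} satisfies
\[
 \bY(x(1+t))=\bY(x)\sum_{v\ge0}\frac{U_v(x)}{u(x)^v}\,t^v.
\]
The entries of $U_v$ have degree at most $v$ and length at most $c^v$. There are positive integers $q_v\le c^v$ such that $q_vU_0,\dots,q_vU_v$ have entries in $\Z[x]$.
\end{lemma}

\begin{proof}
The coefficient of $t^v$ on the left is $\binom\theta v\bY$. So we can take $U_0=I$ and
\[
 (v+1)U_{v+1}=u\,\theta U_v+\big(A+v(1728x-u)I\big)U_v.
\]
This gives the bounds for the degree and the length. The last assertion is Galochkin's condition for \eqref{eq:system}. By the theorem of D.~V.~Chudnovsky and G.~V.~Chudnovsky (\cite{CC85}, see also \cite[Chapter~VIII]{DGS}), it holds for every system over $\Q(x)$ having a solution whose components are $G$-functions linearly independent over $\Qb(x)$. The solution $\sqrt u\,(-\theta F,F)$ has this property by Lemma~\ref{lem:dense}.
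\end{proof}

Following A.~I.~Galochkin \cite{Ga}, put $Q=\prod_{i=1}^{2k}q_{\lfloor D/i\rfloor}$. Then
\[
 \log Q\le cD(1+\log2k)\le cD\log X.
\]

\begin{lemma}\label{lem:arith}
Let $P\in\cV$ be small, let $r<n$ and $v<D$. There is $G\in\Z[z,x,\bY]$ such that, for every ordinary point $p$,
\[
 G(\alpha,x_p,\by_p)=(2n)!\,r!\,Q\,u(x_p)^v\times\big(\text{coefficient of $s^rt^v$ in $\Phi_{P,p}$}\big).
\]
It satisfies $\deg_zG\le2n$, $\deg_xG\le3D$, $\deg_{\bY}G\le2k$, and its length is at most $X^{cD}$.
\end{lemma}

\begin{proof}
Consider a monomial $(z^i/i!)\,x^jY_0^{e_0}Y_1^{e_1}$ of $P$, and put $l=e_0+e_1$. Its contribution to $\Phi_{P,p}$ is the product of $e^{ls}(\alpha+s)^i/i!$ and a series in $t$. The coefficient of $s^r$ in the first factor, multiplied by $(2n)!\,r!$, is an integer polynomial in $\alpha$ of degree at most $2n$ and length at most $(2n)!\,(2k+1)^n$.

The series in $t$ is $x_p^j(1+t)^j$ times a product of $l$ components of $\bY_p(x_p(1+t))$. We expand it by Lemma~\ref{lem:galochkin}. Each term in the coefficient of $t^v$ involves a product of entries of $U_{v_1},\dots,U_{v_l}$, where $v_1\ge\dots\ge v_l$ and $v_1+\dots+v_l\le v$. Since $v_e\le D/e$ for each $e$, the integer $Q$ clears the denominator of this product. After multiplication by $Qu(x_p)^v$, the coefficient of $t^v$ is thus an integer polynomial in $x_p,\by_p$. Its degree in $x_p$ is at most $j+v$, and its length is at most $Qc^D(2D)^{2k}$.

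Summing over the monomials, we find that $G$ has length at most $X^D(2n)!\,Qc^De^{Cn}$. By \eqref{eq:sizes}, this is at most $X^{cD}$.
\end{proof}

\begin{lemma}\label{lem:analytic}
Assume \eqref{eq:hyp}, and let $G$ be as in Lemma~\ref{lem:arith}. If $p\in\cP_X$ and $|x_p|\le r_1$, then
\[
 |G(\alpha,x_p,\by_p)|\le X^{cD}\,(|x_p|/r_1)^M.
\]
\end{lemma}

\begin{proof}
Let $a$ be given by Lemma~\ref{lem:points} (iii). Then $a\in\cA$ and $|a|\ge1$, and we have
\begin{equation}\label{eq:precision}
 n^{-m_a}\le|x_p|^M\quad\text{and}\quad e^{-\nu XM}\le|x_p|^M.
\end{equation}
By \eqref{eq:hyp} we have $|\beta|\le c$, and we can write $\Theta=\beta e^{\alpha+\eta}$ with $|\eta|\le ce^{-\nu XM}\le1$.

Let $|s|\le1$ and $|t|\le1/2$. Put $x=x_p(1+t)$ and $\bY=e^s\bY_p(x)$. Since $\cP_X$ is finite, the components of $\bY$ are bounded by $C$. Moreover $\ell(x,\bY)=a\Theta e^s=a\beta e^{\alpha+s+\eta}$, so that
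\begin{equation}\label{eq:onhyp}
 P(\alpha+s+\eta,x,\bY)=R_{P,a\beta}(\alpha+s+\eta,x,Y_1).
\end{equation}
Put $\varrho=n/(2k+1)$ and keep $Y_1$ fixed. On the bidisc of radii $(\varrho,r_0)$, the function $R_{P,a\beta}(\cdot,\cdot,Y_1)$ is bounded by $CDX^De^{(2k+1)\varrho}\le X^De^{Cn}$. Its Taylor series lies in $(z^{m_a},x^M)$. We have $|\alpha+s+\eta|\le R_0+2\le\varrho/2$ and $|x|\le2|x_p|\le r_0/2$. By Cauchy's inequalities, the modulus of \eqref{eq:onhyp} is at most
\[
 4X^De^{Cn}\Big(\Big(\frac{R_0+2}\varrho\Big)^{m_a}+\Big(\frac{2|x_p|}{r_0}\Big)^M\Big)\le X^De^{Cn}\Big(\frac{|x_p|}{r_1}\Big)^M,
\]
where we used $m_a\le Cn$ and \eqref{eq:precision}. The left-hand side of \eqref{eq:onhyp} differs from $\Phi_{P,p}(s,t)$ by at most $|\eta|X^De^{Cn}$. By \eqref{eq:precision}, the function $\Phi_{P,p}$ satisfies a bound of the same form. Its coefficient of $s^rt^v$ is at most $2^D$ times this bound. Finally $(2n)!\,r!\,Q\,|u(x_p)|^v\le X^{cD}$.
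\end{proof}

\begin{proposition}\label{prop:vanish}
Assume \eqref{eq:hyp}. Then $J(P)=0$ for each small $P\in\cV$.
\end{proposition}

\begin{proof}
Suppose that $\xi=G(\alpha,x_p,\by_p)\ne0$ for some $p\in\cB$ and some $G$ as in Lemma~\ref{lem:arith}. We apply the product formula to $\xi$ in the field $K_2=K_1(x_p,\by_p)$.

Let $\sigma:K_2\to\C$ be an embedding which fixes $K_1$. Then $\sigma\xi=G(\alpha,\sigma x_p,\sigma\by_p)$, and $(\sigma x_p,\sigma\by_p)\in\cP_X$ by Lemma~\ref{lem:points} (i). If $|\sigma x_p|\le r_1$, we bound $|\sigma\xi|$ by Lemma~\ref{lem:analytic}. At all other embeddings, and at the finite places, we use only the degrees, the length and the integrality of $G$. This gives
\[
 0\le cD\log X+2n\,h(\alpha)+3D\,h(x_p)+C-\frac M{[K_2:\Q]}\sum_{\sigma|_{K_1}=\mathrm{id}}\log^+\frac{r_1}{|\sigma x_p|},
\]
where $C$ accounts for the height of $\by_p$. The sum has $[K_2:K_1]$ terms. By Lemma~\ref{lem:B} (ii), their mean is at least $h(x_p)+\log r_1\ge h(x_p)/2$. Using \eqref{eq:sizes} and dividing by $D$, we get
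\[
 \Big(\frac\mu{2d}-3\Big)h(x_p)\le c_3\log X.
\]
Since $h(x_p)\ge c_1\log X$, this is impossible when $\mu>2d(3+c_3/c_1)$.
\end{proof}

\section{Zero estimates}\label{sec:zero}

We now bound the rank of $J$ on $\cV$ from below. Hypothesis \eqref{eq:hyp} is not used in this section.

\begin{lemma}\label{lem:wronskian}
For each integer $l\ge0$ there is $D_0(l)$ with the following property. Let $D\ge D_0(l)$, and let $B\in\C[x,\bY]$ satisfy $\deg_xB\le D$ and $\deg_{\bY}B\le l$. Suppose that $B(x,\bY_p(x))$ vanishes to order at least $D$ at $x_p$, for $2(l+1)^2$ ordinary points $p$ with distinct $x_p$. Then $B=0$.
\end{lemma}

\begin{proof}
Suppose that $B\neq0$. Let $\mathcal W$ be the complex span of the functions $B(x,\bY(x))$, where $\bY(x)$ runs over the solutions of \eqref{eq:system} near a fixed non-singular point. It is stable under monodromy. Writing $\bY(x)$ in a basis of solutions, we see that its dimension $\rho$ satisfies $1\le\rho\le(l+1)^2$. The Wronskian of a basis of $\mathcal W$ is non-zero, and monodromy multiplies it by constants. It can therefore be written as $x^{e}u^{e'}g(x)$, where the real parts of $e,e'$ lie in $[0,1)$ and $g$ is holomorphic on $\C\setminus\{0,1/1728\}$.

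The singularities of \eqref{eq:system} are regular. So, in sectors of bounded angle, the elements of $\mathcal W$ and their first $\rho$ derivatives are $O(|x-x_1|^{-l'})$ near $x_1\in\{0,1/1728\}$ and $O(|x|^{D+l'})$ near $\infty$, where $l'$ depends only on $l$. Hence $g$ is a rational function with at most $\rho(D+3l')+2$ poles, and at most as many zeros.

At each of the given points, the continuation of $\mathcal W$ contains a function of order at least $D$, which is non-zero by Lemma~\ref{lem:dense}. So $g$ has order at least $D-\rho$ there. Thus $2(l+1)^2(D-\rho)\le\rho(D+3l')+2$, which is false for large $D$.
\end{proof}

\begin{lemma}\label{lem:unit}
There is $P^*\in\cI$ with $\deg_zP^*<n$, $\deg_xP^*<D$ and $\deg_{\bY}P^*\le k$, such that $P^*(\alpha,x_p,\by_p)\ne0$ for all $p\in\cB$.
\end{lemma}

\begin{proof}
Let $\cI_e$ be the space of $P\in\cI$ with $\deg_zP<n$, $\deg_xP\le e$ and $\deg_{\bY}P\le k$. Let $\rho(e)$ be the dimension of its span over $\C(x)$. The function $\rho(e)$ is non-decreasing, and it is positive for $e\ge\lfloor D/2\rfloor$ by Lemma~\ref{lem:ideal} (iii). By \eqref{eq:sizes} it is at most $n(k+1)^2\le D/4$. So there is $e<D$ with $\rho(e)=\rho(e+1)=:\rho\ge1$.

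Choose $P_1,\dots,P_\rho\in\cI_e$, linearly independent over $\C(x)$, with $\sum_i\deg_xP_i$ minimal. Fix $p\in\cB$. We claim that the polynomials $P_i(z,x_p,\bY)$ are linearly independent over $\C$. Otherwise some non-trivial combination $\sum_i\lambda_iP_i$ is divisible by $x-x_p$, and the quotient lies in $\cI_e$ by Lemma~\ref{lem:ideal} (ii). Among the $P_i$ with $\lambda_i\neq0$, replace one of largest degree by this quotient. This contradicts the minimality and proves the claim.

By Lemma~\ref{lem:ideal} (i) we have $\delta P_i\in\cI_{e+1}$. Hence $\delta P_i=\sum_jb_{ij}P_j$ with $b_{ij}\in\C(x)$, and the claim shows that the $b_{ij}$ have no pole at $x_p$. The functions $\phi_i(x)=P_i(\alpha,x,\bY_p(x))$ satisfy
\[
 xu\,\phi_i'=\sum_jb_{ij}\phi_j,
\]
a linear system which is non-singular at $x_p$. If all the $\phi_i$ vanish at $x_p$, they vanish identically. By Lemma~\ref{lem:dense}, each $P_i$ is then divisible by $z-\alpha$, and hence so is each element of $\cI_e$. Since $\alpha\ne0$, Lemma~\ref{lem:ideal} (ii) shows that this fails for a non-zero element of $\cI_e$ of least degree in $z$.

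So for each $p\in\cB$ some $P_i$ is non-zero at $(\alpha,x_p,\by_p)$. We take for $P^*$ a general linear combination of the $P_i$.
\end{proof}

\begin{proposition}\label{prop:rank}
We have $\rank(J|_{\cV})\ge c_1X^2Dn/8$.
\end{proposition}

\begin{proof}
Put $l=\lfloor X\sqrt{c_1/2}\rfloor-1$, so that $l\le k$ and $2(l+1)^2\le\#\cB$. Let $\mathcal U$ be the space of polynomials $B$ with $\deg_zB<n$, $\deg_xB<D$ and $\deg_{\bY}B\le l$. Its dimension is at least $nD(l+1)^2/2\ge c_1X^2Dn/8$. We have $P^*\mathcal U\subset\cV$, and $J(P^*)$ is a unit by Lemma~\ref{lem:unit}. It is therefore enough to show that $J$ is injective on $\mathcal U$.

Let $B\in\mathcal U$ be non-zero. Write $B=(z-\alpha)^rB_1$ with $r<n$ and $B_1(\alpha,x,\bY)\ne0$. The coefficient of $s^r$ in $\Phi_{B,p}$ is $B_1(\alpha,x,\bY_p(x))$, evaluated at $x=x_p(1+t)$. If $J(B)=0$, this function has order at least $D$ at $x_p$ for each $p\in\cB$. This contradicts Lemma~\ref{lem:wronskian}.
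\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We choose $\mu$ as in the proof of Proposition~\ref{prop:vanish}, then $\kappa$ as in the proof of Lemma~\ref{lem:ideal}. We then take $X$ large, with $\log X>8c_2\kappa\mu^3/c_1$, and finally $n_0$. If \eqref{eq:hyp} holds, then Propositions~\ref{prop:small}, \ref{prop:vanish} and~\ref{prop:rank} give
\[
 \frac{c_1}8X^2Dn\ \le\ \rank(J|_{\cV})\ \le\ c_2\kappa\mu^3\,\frac{X^2Dn}{\log X},
\]
contrary to the choice of $X$. Hence
\[
 |\Theta-\beta e^\alpha|>e^{-\nu XM}\ge e^{-Cn\log n}.
\]
Since $n$ is the least integer satisfying \eqref{eq:n}, the quantity $n\log n$ is at most $h(\beta)+H(\alpha)^\ee$ times a constant depending only on $n_0$ and $\ee$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
Both statements say that $\Theta\neq\beta e^\alpha$ for all $\alpha,\beta\in\Qb$ and both choices of $\Theta$. This follows from Theorem~\ref{main} if $\alpha\ne0$, and from Schneider's theorem \cite{Sch} if $\alpha=0$.
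\end{proof}

All elliptic curves over $\Qb$ with CM by $K$ are isogenous, so their periods lie in $\Qb\,\omega$. This family is stable under complex conjugation. In particular $\bar\omega\in\Qb\,\omega$.

\begin{proof}[Proof of Corollary~\ref{cor:faltings}]
Let $K$ be the CM field of $E$. Each conjugate $E^\sigma$ has CM by $K$, so the covolume of its period lattice lies in $\Qb^\times\omega^2$. These covolumes are the arguments of the logarithms in the sum in \eqref{eq:faltings}. Hence $e^{-\hF(E)}\in\Qb^\times\omega$ and $e^{-\hF(E)-\log\pi}\in\Qb^\times\omega/\pi$. We conclude by Corollary~\ref{cor:log}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeta}]
Let $\mathfrak a_1,\dots,\mathfrak a_m$ represent the ideal classes of $K$, and write $\Delta(L)=g_2(L)^3-27g_3(L)^2$ for a lattice $L$. The number $\zeta_K(0)$ is rational and non-zero. Kronecker's limit formula (see \cite{Si}), transported to $s=0$ by the functional equation, reads
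\[
 \frac{\zeta_K'(0)}{\zeta_K(0)}=\frac1m\sum_{i=1}^m\log\big(\mathrm N(\mathfrak a_i)\,|\Delta(\mathfrak a_i)|^{1/6}\big).
\]
Since $\Delta(\omega\mathfrak a_i)=\omega^{-12}\Delta(\mathfrak a_i)$ is algebraic, the right-hand side is twice a logarithm of an element of $\Qb^\times\omega$. The functional equation also gives
\[
 \gamma_K-2\gamma=\log\frac{4\pi^2}{|d_K|}-\frac{\zeta_K'(0)}{\zeta_K(0)},
\]
which is $-2$ times a logarithm of an element of $\Qb^\times\omega/\pi$. Corollary~\ref{cor:log} applies to both numbers.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
The lemniscate constant $\varpi=\Gamma(1/4)^2/(2\sqrt{2\pi})$ is a period of $y^2=4x^3-4x$, and $\pi/\varpi$ is the arithmetic-geometric mean of $1$ and $\sqrt2$. Thus
\[
 e\varpi,\qquad \varpi/e,\qquad \log\varpi,\qquad \log\mathrm{AGM}(1,\sqrt2),\qquad \zeta_{\Q(i)}'(0)=-\frac14\log\frac{\Gamma(1/4)^4}{4\pi}
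\]
are transcendental. Theorem~\ref{main}, with $\alpha=\pm1$ and $\beta\in\Q$, also shows that $e\varpi$ and $\varpi/e$ are not Liouville numbers.
\end{example}

\begin{example}
The non-zero periods of $y^2=4x^3-4$ are algebraic multiples of $\Gamma(1/3)^3/\pi$. Hence
\[
 3\log\Gamma(1/3)-\log\pi\quad\text{and}\quad 3\log\Gamma(1/3)-2\log\pi
\]
are transcendental.
\end{example}

\begin{thebibliography}{99}

\bibitem{An} Y.~Andr\'e, \emph{$G$-fonctions et transcendance}, J. reine angew. Math. \textbf{476} (1996), 95--125.

\bibitem{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{BHK} Yu.~Bilu, P.~Habegger and L.~K\"uhne, \emph{No singular modulus is a unit}, Int. Math. Res. Not. (2020), no.~24, 10005--10041; arXiv:1805.07167.

\bibitem{Bo} E.~Bombieri, \emph{On $G$-functions}, in Recent progress in analytic number theory, Vol.~2, Academic Press, 1981, 1--67.

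\bibitem{BV} E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem{CC85} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. \textbf{1135}, Springer, 1985, 9--51.

\bibitem{CC88} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Approximations and complex multiplication according to Ramanujan}, in Ramanujan revisited, Academic Press, 1988, 375--472.

\bibitem{CC26} G.~V.~Chudnovsky and D.~V.~Chudnovsky, \emph{Irrationality exponents of real CM elliptic periods and powers of the lemniscate period}, arXiv:2610.31112.

\bibitem{Ch} G.~V.~Chudnovsky, \emph{Contributions to the theory of transcendental numbers}, Math. Surveys Monogr. \textbf{19}, Amer. Math. Soc., 1984.

\bibitem{Chgraded} G.~V.~Chudnovsky, \emph{On some applications of Diophantine approximations}, Proc. Nat. Acad. Sci. U.S.A. \textbf{81} (1984), 1926--1930.

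\bibitem{Cox} D.~A.~Cox, \emph{Primes of the form $x^2+ny^2$}, Wiley, 1989.

\bibitem{DGS} B.~Dwork, G.~Gerotto and F.~J.~Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Stud. \textbf{133}, Princeton Univ. Press, 1994.

\bibitem{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{FR} S.~Fischler and T.~Rivoal, \emph{Relations between values of arithmetic Gevrey series, and applications to values of the Gamma function}, J. Number Theory \textbf{261} (2024), 36--54.

\bibitem{Ga} A.~I.~Galochkin, \emph{Estimates from below of polynomials in the values of analytic functions of a certain class}, Math. USSR Sb. \textbf{24} (1974), 385--407.

\bibitem{GMR} S.~Gun, M.~R.~Murty and P.~Rath, \emph{Transcendence of the log gamma function and some discrete periods}, J. Number Theory \textbf{129} (2009), 2154--2165.

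\bibitem{HW} A.~Huber and G.~W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge Univ. Press, 2022.

\bibitem{KZ} M.~Kontsevich and D.~Zagier, \emph{Periods}, in Mathematics unlimited, 2001 and beyond, Springer, 2001, 771--808.

\bibitem{Ma} D.~Masser, \emph{Elliptic functions and transcendence}, Lecture Notes in Math. \textbf{437}, Springer, 1975.

\bibitem{MM} M.~R.~Murty and V.~K.~Murty, \emph{Transcendental values of class group $L$-functions}, Math. Ann. \textbf{351} (2011), 835--855.

\bibitem{Ne} Yu.~V.~Nesterenko, \emph{Modular functions and transcendence questions}, Sb. Math. \textbf{187} (1996), 1319--1348.

\bibitem{Sch} Th.~Schneider, \emph{Arithmetische Untersuchungen elliptischer Integrale}, Math. Ann. \textbf{113} (1937), 1--13.

\bibitem{Sh} A.~B.~Shidlovskii, \emph{Transcendental numbers}, de Gruyter, 1989.

\bibitem{Si} C.~L.~Siegel, \emph{Advanced analytic number theory}, Tata Institute of Fundamental Research, 1980.

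\bibitem{Za} D.~Zagier, \emph{Elliptic modular forms and their applications}, in The 1-2-3 of modular forms, Springer, 2008, 1--103.

\end{thebibliography}

\end{document}
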